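\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title[The variance of high divisor functions]
{Lower bounds for the variance of high divisor functions in the full range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
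Let $V_k(X,H)$ be the variance of the sum of $d_k(n)$ over intervals of
length $H$ starting in $[X,2X]$. Put $X=T^c$ and $H=X/T$. Keating, Rodgers,
Roditty-Gershon and Rudnick conjectured that $V_k(X,H)$ has order
$H(\log X)^{k^2-1}$ for $1<c<k$. For each sufficiently large integer $k$
we prove, unconditionally, that
\[
 V_k(X,H)\gg H(\log X)^{k^2-1}
\]
in the whole of this range, apart from arbitrarily small neighbourhoods
of $O_k(1)$ values of $c$, which may depend on $T$. For every $c$ in the
range we obtain $V_k(X,H)\gg H(\log X)^{k^2-C}$ with an absolute constant
$C$. The corresponding bounds hold in arithmetic progressions to every
large prime modulus.
\end{abstract}

\maketitle

\section{Introduction}

Let $d_k(n)$ denote the $k$-fold divisor function, and write
\[
 \Delta_k(x)=\sum_{n\le x}d_k(n)-\Res_{s=1}\frac{\zeta(s)^kx^s}{s},
 \qquad
 V_k(X,H)=\frac1X\int_X^{2X}|\Delta_k(x+H)-\Delta_k(x)|^2\dd x .
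\]
Keating, Rodgers, Roditty-Gershon and Rudnick
\cite[Conjecture~1.1]{KRRR} predicted that for fixed $1<c<k$,
\begin{equation}\label{eq:conjecture}
 V_k(X,H)\sim a_k\gamma_k(c)H(\log T)^{k^2-1}
 \qquad (X=T^c,\ H=X/T,\ T\to\infty).
\end{equation}
Here $a_k>0$ is an Euler product and $\gamma_k$ is a piecewise polynomial
which is positive on $(0,k)$. The range $1<c<k$ corresponds to
$1<H<X^{1-1/k}$. For a prime $q$ they conjectured the same formula, with
$T=q$, for
\[
 \operatorname{Var}_k(X;q)=\frac1{\varphi(q)}
 \sum_{\substack{b\bmod q\\(b,q)=1}}
 \Bigg|\sum_{\substack{n\le X\\n\equiv b\bmod q}}d_k(n)
 -\frac1{\varphi(q)}\sum_{\substack{n\le X\\(n,q)=1}}d_k(n)\Bigg|^2 .
\]

For $k=2$, formula \eqref{eq:conjecture} follows from work of Jutila
\cite{Jutila} and Ivi\'c \cite{Ivic}. For general $k$ the known cases of
the two conjectures lie at the ends of the range. Assuming the Lindel\"of
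hypothesis, Lester \cite{Lester} proved a version of \eqref{eq:conjecture}
for $k-1<c<k$. Smoothed versions in progressions were proved by Kowalski
and Ricotta \cite{KR} for $k-1/2<c<k$ and by Nguyen \cite{Nguyen} for
$k-1<c<k$. With an average over $q$, Rodgers and Soundararajan \cite{RS}
treated $c<1+2/k$ (see also \cite{BF}). Bettin and Conrey \cite{BC} deduced
both conjectures from shifted moment conjectures. The Riemann hypothesis
gives $V_k(X,H)\ll H(\log X)^{k^2+o(1)}$; see Milinovich and
Turnage-Butterbaugh \cite{MTB} and Baluyot and Castillo \cite{BaCa}.

For lower bounds, the closest earlier result is the following theorem of
Harper and Soundararajan \cite[Theorem~2]{HS}, later extended to other
multiplicative functions by Mastrostefano \cite{Mastro}.

\begin{thm*}
Let $k\ge2$ and $\eps>0$ be fixed. For large $X$ and
$X^{1/2+\eps}\le Q\le X$,
\[
 \sum_{q\le Q}\sum_{b\bmod q}
 \Bigg|\sum_{\substack{n\le X\\n\equiv b\bmod q}}d_k(n)
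 -\frac1{\varphi(q/(b,q))}\sum_{\substack{n\le X\\(n,q)=(b,q)}}d_k(n)\Bigg|^2
 \gg_{k,\eps}QX(\log X)^{k^2-1}.
\]
\end{thm*}

This covers $c<2$ on average over the modulus. For $2<c<k-1$ we have found
no unconditional lower bound in the literature with the predicted power
of $X$. Our first theorem gives the predicted order across the full range,
once $k$ exceeds an absolute constant. All our results are unconditional.

\begin{thm}\label{thm:main}
There are absolute constants $k_0$ and $\delta>0$, and for each integer
$k\ge k_0$ a number $B_k$, with the following property. For every $\eps>0$
and $T\ge T_0(k,\eps)$ there is a set
$\mathcal E\subset[\delta k,(1-\delta)k]$ of at most $B_k$ points such that
\[
 V_k(X,H)\gg_{k,\eps}H(\log X)^{k^2-1}\qquad(X=T^c,\ H=X/T),
\]
uniformly for all $c\in[1,k-\eps]$ at distance at least $\eps$ from
$\mathcal E$.
\end{thm}

Near an exceptional point we lose only a power of $\log X$ that does not
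depend on $k$.

\begin{thm}\label{thm:all}
There is an absolute constant $C$ such that for $k\ge k_0$, $\eps>0$ and
$X\ge X_0(k,\eps)$,
\[
 V_k(X,H)\gg_{k,\eps}H(\log X)^{k^2-C}
 \qquad\text{for every }1\le H\le X^{1-1/k-\eps}.
\]
Moreover, for all but at most $B_k$ values of $\theta\in[0,1-1/k)$,
\[
 \limsup_{X\to\infty}\frac{V_k(X,X^\theta)}{X^\theta(\log X)^{k^2-1}}>0 .
\]
\end{thm}

Thus square-root cancellation is best possible, in mean square, for every
length $H=X^\theta$ with $\theta<1-1/k$. The exponent $1-1/k$ is the
natural limit, since $V_k(X,H)\ll X^{1-1/k}$ for $H\le X$ under the Riemann
hypothesis (see \cite[Section~1]{KRRR}).

In progressions no average over the modulus is needed. As in the definition
of $V_k$, we let the endpoint run over a dyadic interval, and put
\[
 U_k(X,q)=\frac1X\int_X^{2X}\operatorname{Var}_k(x;q)\dd x .
\]

\begin{thm}\label{thm:ap}
Let $k\ge k_0$ and $\eps>0$, and let $q\ge q_0(k,\eps)$ be prime. Uniformly
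for $X=q^c$ with $1\le c\le k-\eps$,
\[
 U_k(X,q)\gg_{k,\eps}\frac Xq(\log X)^{k^2-C}.
\]
There is also a set $\mathcal E\subset[\delta k,(1-\delta)k]$ of at most
$B_k$ points such that this holds with $C=1$ whenever $c$ is at distance at
least $\eps$ from $\mathcal E$.
\end{thm}

These theorems concern only the lower bound in \eqref{eq:conjecture}, and
they do not cover small $k$. The constants $k_0$ and $C$ come from a
compactness argument, and we have not computed them. The conjectures predict
that $\mathcal E$ may be taken empty, which we do not prove.

In Section~\ref{sec:lower} we show that the high peaks of $\zeta(1/2+it)$
for $t\asymp T$ already produce the required variance. We select peaks by a
resonator, as in Soundararajan \cite{Sound}, and control them by a
mollifier, as in Selberg \cite{Selberg}. The passage to the Steinhaus model,
and the gain of a factor $\log T$ from the position of a peak in a unit
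interval, follow the treatment of high moments by Harper \cite{Harper},
Szab\'o \cite{Szabo} and Dong, Wang and Zhang \cite{DWZ}. Our resonator has
exponent $k$ at the small primes, but an exponent independent of $k$ at the
large primes. As a result the peaks have the height relevant to the $2k$th
moment, while their shapes on the scale $1/\log T$ are close to a compact
class $\cF$ of entire functions that is independent of $k$. (For the
conjectural limit of $\zeta$ on this scale at a typical height, see
\cite{CNN}.) A peak of shape $F$ contributes through the Fourier transform
of $F^k$ at the frequency $c$.

Section~\ref{sec:fourier} shows that for large $k$ the zeros of this
transform in $(0,k)$ have bounded order, for every $F\in\cF$. Near the ends
of the interval we use the saddle-point method. In the middle we apply the
maximum principle to a Wronskian, of the kind used for the polynomial $abc$
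theorem \cite{Stothers}. A related non-vanishing result for constant terms
of powers of a Laurent polynomial is due to Duistermaat and van der Kallen
\cite{DvdK}.

\section{Proof of the lower bounds}\label{sec:lower}

Put $N=\log T$, $X=T^c$ and $H=X/T$, where $1\le c\le k$. We treat two
families of completely multiplicative functions $\omega$ at the same time.
\begin{enumerate}
\item[(I)] $\omega(n)=n^{-it}$ with $t$ uniform in $[T,2T]$. Here
$L(s,\omega)=\zeta(s+it)$, and we put $\mathcal V=V_k(X,H)$.
\item[(II)] $T=q$ is prime and $\omega(n)=\chi(n)n^{-it}$, with $\chi$
uniform among the non-principal characters modulo $q$ and $t$ independent
and uniform in $[0,1]$. Here $L(s,\omega)=L(s+it,\chi)$, and we put
$\mathcal V=U_k(X,q)$.
\end{enumerate}
Write $\E$ for the average over the family, and set
\[
 \cL(z)=\cL_\omega(z)=L(1/2+z/N,\omega).
\]
The functional equation has the form
$L(s,\omega)=Y(s)\overline{L(1-\bar s,\omega)}$, that is,
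\begin{equation}\label{eq:fe}
 \cL(z)=Y(1/2+z/N)\,\overline{\cL(-\bar z)}.
\end{equation}
The factor $Y$ is holomorphic for $\Re s\le1/2$. By Stirling's formula,
uniformly in $\omega$,
\begin{equation}\label{eq:stirling}
 |Y(\sigma+i\tau)|\ll\bigl(T(2+|\tau|)\bigr)^{1/2-\sigma}
 \qquad(-20\le\sigma\le1/2),
\end{equation}
and $|Y(1/2+z/N)|\to e^{-\Re z}$ locally uniformly in $z$ as $T\to\infty$.

\subsection{A compact class of entire functions}

Put $a=48\,\Gamma(7/8)$, and use the principal branch of $z^{1/8}$. Given a
constant $A\ge2$, let $\cF$ be the set of entire functions $F$ such that
\begin{align}
 |F(-\bar z)|&=e^{\Re z}|F(z)| &&(z\in\C),\label{eq:F1}\\
 |F(z)\exp(az^{1/8})|&\le(2+|z|)^{A} &&(\Re z\ge0),\label{eq:F2}\\
 |F(z)\exp(az^{1/8})|&\ge(2+|z|)^{-A} &&(\Re z\ge A\log(2+|z|)).
 \label{eq:F3}
\end{align}
By Montel's theorem, $\cF$ is compact under locally uniform convergence.
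For $F\in\cF$ and a positive integer $k$ define
\[
 \Phi_F(c)=\frac1{2\pi}\int_\R F(iy)^ke^{icy}\dd y .
\]
By \eqref{eq:F2}, $F(iy)$ decays faster than any power of $|y|$, uniformly
on $\cF$. Hence $\Phi_F^{(j)}(c)$ is continuous in $(F,c)$ for every $j\ge0$.

The theorems follow from the next two propositions. The first is proved in
Section~\ref{sec:random}, and it fixes the value of $A$. The second is
proved in Section~\ref{sec:fourier}.

\begin{proposition}\label{prop:peaks}
There are absolute constants $A\ge2$ and $x_0\ge1$ with the following
property. Let $k\ge6$, $0<\eta<1$ and $T\ge T_0(k,\eta)$. In either family
there are a function $F\in\cF$ and a measurable set $\cG$, on which
$\cL(x_0)\ne0$, such that
\begin{equation}\label{eq:mass}
 \E\,\one_\cG|\cL(x_0)|^{2k}\gg_{k,\eta}N^{k^2},
\end{equation}
and for each $\omega\in\cG$ the function $F_\omega(z)=\cL(z)/\cL(x_0)$
satisfies
\begin{align}
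 |F_\omega(z)-F(z)|&\le\eta &&(|z|\le1/\eta),\label{eq:close}\\
 |F_\omega(x+iy)|&\ll(1+|y|)^{-2}(1+|y|/N)^{12}
 &&(0\le x\le x_0,\ y\in\R).\label{eq:decay}
\end{align}
The constant in \eqref{eq:decay} is absolute.
\end{proposition}

\begin{proposition}\label{prop:zeros}
There are absolute constants $k_0$, $J$ and $0<\delta<1/2$ such that the
following hold for all $k\ge k_0$ and $F\in\cF$.
\begin{enumerate}
\item[(i)] If $0<\min(c,k-c)\le\delta k$, then $\Phi_F(c)\ne0$.
\item[(ii)] If $\delta k\le c\le(1-\delta)k$, then $\Phi_F^{(j)}(c)\ne0$ for
some $0\le j\le J$.
\end{enumerate}
\end{proposition}

We may assume that $k_0\ge\max(J,6)$.

\subsection{Reduction to the Fourier transform}

\begin{lemma}\label{lem:transfer}
Let $k\ge6$, $\eta_0>0$ and $T\ge T_0(k,\eta_0)$. In either family there is
$F\in\cF$ such that
\[
 \mathcal V\gg_{k,\eta_0}HN^{k^2-1-2j}
\]
for all $1\le c\le k$ and $0\le j\le k$ with $|\Phi_F^{(j)}(c)|\ge\eta_0$.
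\end{lemma}

\begin{proof}
Take $F$ and $\cG$ from Proposition~\ref{prop:peaks}, with $\eta$ small in
terms of $k$ and $\eta_0$.

We first note that $\cG$ is sparse. Let $\omega,\omega'\in\cG$ have
parameters $t,t'$ with $|t-t'|\le1$, and the same character in case (II).
With $y=N(t'-t)$ we have $\cL_{\omega'}(z)=\cL_\omega(z+iy)$. So
\eqref{eq:decay} gives
\[
 1=|F_\omega(x_0+iy)F_{\omega'}(x_0-iy)|\ll(1+|y|)^{-4},
\]
and $|t-t'|\ll1/N$. Thus, for each fixed $\chi$ in case (II),
\begin{equation}\label{eq:sparse}
 \operatorname{meas}\{t\in[t_0,t_0+1]:\omega\in\cG\}\ll1/N
 \qquad(t_0\in\R).
\end{equation}

Write $\widetilde W(s)=\int_0^\infty W(\xi)\xi^{s-1}\dd\xi$. Fix
$W_0\in C_c^\infty((1,2))$ with $\widetilde W_0(0)=1$, and put
$W_j=(-\xi\,\mathrm d/\mathrm d\xi)^jW_0$, so that
$\widetilde W_j(s)=s^j\widetilde W_0(s)$. For each $\omega$ let $W$ be a
smooth function supported in $[1,3]$ such that
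\begin{equation}\label{eq:W}
 \|(W-W_j)^{(\ell)}\|_\infty\ll_{k,\ell}1/T\qquad(\ell\ge0).
\end{equation}
Define
\[
 I(\omega)=\frac1{2\pi}\int_\R L(1/2+iv,\omega)^kX^{iv}\widetilde W(iv)\dd v .
\]
For $\omega\in\cG$ substitute $v=y/N$. The Mellin transforms decay rapidly,
so \eqref{eq:decay} and \eqref{eq:W} give
\[
 I(\omega)=\frac{\cL(x_0)^k}{N^{j+1}}
 \left(\frac1{2\pi}\int_\R F_\omega(iy)^k(iy)^je^{icy}
 \widetilde W_0(iy/N)\dd y+O_k\Bigl(\frac{N^j}{T}\Bigr)\right).
\]
The last integrand is $O_k((1+|y|)^{-k})$. By \eqref{eq:close}, the
expression in parentheses is therefore $\Phi_F^{(j)}(c)+O_k(\eta)+o(1)$ as
$T\to\infty$, uniformly in $c$. Its modulus is at least $\eta_0/2$. Now
\eqref{eq:mass} yields
\[
 \E\,\one_\cG|I(\omega)|^2\gg_{k,\eta_0}N^{k^2-2-2j}.
\]
It remains to choose $W$ so that
\begin{equation}\label{eq:bessel}
 \E\,\one_\cG|I(\omega)|^2\ll_k\frac{\mathcal V}{HN}.
\end{equation}

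\emph{Short intervals.} For $T\le t\le2T$ put
\[
 m_t(\xi)=\int_0^1e^{itv/(T\xi)}\dd v,\qquad
 h_t(x)=\frac{x^{-1/2-it}}{H}\,\frac{W_j}{m_t}\Bigl(\frac xX\Bigr),
\]
with $W_j/m_t=0$ outside $[1,2]$. For $1\le\xi\le2$ we have
$1/2\le t/(T\xi)\le2$, so $|m_t(\xi)|\ge\sin1$. Hence every derivative of
$W_j/m_t$ is bounded uniformly in $t$. For $u>H$,
\[
 \int_{u-H}^uh_t(x)\dd x=u^{-1/2-it}W(u/X),\qquad
 W(\xi)=\int_0^1\Bigl(1-\frac v{T\xi}\Bigr)^{-1/2-it}
 \frac{W_j}{m_t}\Bigl(\xi-\frac vT\Bigr)\dd v .
\]
On $[1,3]$ the first factor in the last integrand is
$e^{itv/(T\xi)}+O(1/T)$, and likewise for its derivatives in $\xi$. So $W$
satisfies \eqref{eq:W}. By Fubini's theorem and Mellin inversion,
\[
 \int_X^{2X}\bigl(\Delta_k(x+H)-\Delta_k(x)\bigr)h_t(x)\dd x
 =\int_0^\infty u^{-1/2-it}W(u/X)\dd\Delta_k(u)=I(\omega).
\]
Indeed, when the Mellin integral is moved to the critical line, the residue
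at the pole of $\zeta^k$ cancels the main term subtracted in $\Delta_k$.

Two integrations by parts give
$|\int h_t\overline{h_{t'}}\dd x|\ll_kH^{-2}(1+|t-t'|)^{-2}$. By
\eqref{eq:sparse}, the integral of this over $t'\in\cG$ is
$O_k(H^{-2}N^{-1})$. Schur's test and duality now give
\[
 \int_\cG|I(\omega)|^2\dd t\ll_k\frac{X\,V_k(X,H)}{H^2N}.
\]
Dividing by $T=X/H$ proves \eqref{eq:bessel}.

\emph{Progressions.} Take $W=W_j$ and put
$S_\chi(x)=\sum_{n\le x}d_k(n)\chi(n)$. Then
$I(\omega)=\sum_nd_k(n)\chi(n)n^{-1/2-it}W_j(n/X)$. Since $0\le t\le1$,
partial summation and Cauchy--Schwarz give
\[
 |I(\omega)|^2\ll_kX^{-2}\int_X^{2X}|S_\chi(x)|^2\dd x .
\]
Integrate over $t$ using \eqref{eq:sparse}, and average over $\chi$. As
$\sum_{\chi\ne\chi_0}|S_\chi(x)|^2=\varphi(q)^2\operatorname{Var}_k(x;q)$,
we again obtain \eqref{eq:bessel}.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorems~\ref{thm:main}, \ref{thm:all}
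and~\ref{thm:ap}]
Fix $k\ge k_0$ and $\eps>0$. By Proposition~\ref{prop:zeros}, the continuous
function $\max_{j\le J}|\Phi_F^{(j)}(c)|$ has a positive minimum on the
compact set $\cF\times[1,k-\eps]$. Lemma~\ref{lem:transfer} gives
\[
 \mathcal V\gg_{k,\eps}HN^{k^2-1-2J}\qquad(1\le c\le k-\eps).
\]
Since $N\asymp_k\log X$, this proves the first assertions of
Theorems~\ref{thm:all} and~\ref{thm:ap} with $C=2J+1$. For
Theorem~\ref{thm:all} we take $T=X/H$, and use the last bound with a
different $\eps$, noting that $1\le c\le(1/k+\eps)^{-1}<k$.

The zeros of $\Phi_F$ in $(0,k)$ lie in $[\delta k,(1-\delta)k]$. On this
interval we have $\max_{j\le J}|\Phi_F^{(j)}|\gg_k1$ and
$\max_{j\le J+1}|\Phi_F^{(j)}|\ll_k1$, uniformly in $F$. So it splits into
$O_k(1)$ subintervals, on each of which the real or imaginary part of some
$\Phi_F^{(j)}$ with $j\le J$ has no zero. By Rolle's theorem each subinterval
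contains at most $J$ zeros of $\Phi_F$. Hence the set $\mathcal E_F$ of zeros
of $\Phi_F$ in $(0,k)$ has at most $B_k$ elements, with $B_k$ independent
of $F$.

For $F_0\in\cF$, let $\mathcal K(F_0)$ be the compact set of
$c\in[1,k-\eps]$ at distance at least $\eps$ from $\mathcal E_{F_0}$. On this
set $|\Phi_F|$ is bounded below by a positive constant, uniformly for $F$ in
a neighbourhood of $F_0$. Finitely many such neighbourhoods cover $\cF$. So
there is $\eta_0=\eta_0(k,\eps)>0$ such that every $F\in\cF$ satisfies
$|\Phi_F|\ge\eta_0$ on $\mathcal K(F_0)$ for some $F_0$.
Lemma~\ref{lem:transfer} with $j=0$ now proves Theorem~\ref{thm:main} and
the rest of Theorem~\ref{thm:ap}, with $\mathcal E=\mathcal E_{F_0}$.

Finally, take any $B_k+1$ distinct values of $c=1/(1-\theta)$ in $[1,k)$.
Choose $\eps$ so that they lie in $[1,k-\eps]$ and are more than $2\eps$
apart. For each large $T$, Theorem~\ref{thm:main} applies to at least one of
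them. So it applies to one of them for arbitrarily large $T$. This proves the
second assertion of Theorem~\ref{thm:all}.
\end{proof}

\subsection{Random-model estimates}\label{sec:random}

We now prove Proposition~\ref{prop:peaks}. Fix $k\ge6$ and a parameter
$0<\rho\le k^{-8}$, and suppose $T\ge T_0(k,\rho)$. In this subsection all
implied constants are \emph{absolute} unless a dependence is shown. Sums and
products over primes are restricted to $p\le T$. We write $z=x+iy$ and
$u_n=(\log n)/N$. Define
\[
 \kappa(p)=
 \begin{cases}
  6,&p\le k^8,\\
  k,&k^8<p\le T^\rho,\\
  6u_p^{-1/8},&T^\rho<p\le T.
 \end{cases}
\]
For large $T$ we have
\begin{equation}\label{eq:kappa}
 6\le\kappa(p)\le6\min(p,1/u_p)^{1/8}.
\end{equation}
Mertens' theorem gives $\sum_{u/2<u_p\le u}1/p\ll1$ for all $u>0$. Summing
over dyadic ranges, we obtain for $u,v>0$
\begin{equation}\label{eq:primesums}
 \sum_{u_p\le u}\frac{\kappa(p)^2u_p}{p}\ll u^{3/4},\qquad
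 \sum_p\frac{\kappa(p)^2\min(1,vu_p)}{p}\ll v^{1/4}.
\end{equation}

\subsubsection{Products of truncated Euler products}

Fix a smooth non-increasing function $\psi$ with $\psi(u)=1$ for $u\le3/5$
and $\psi(u)=0$ for $u\ge7/10$, such that
$\|\psi^{(\ell)}\|_\infty\le C_0^{\ell+1}\ell!^2$ for all $\ell$ and some
constant $C_0$. For instance, $\psi'$ may be a multiple of
$\exp(-1/((u-3/5)(7/10-u)))$ on $(3/5,7/10)$. As in
\cite[proof of Lemma~3.1]{DWZ}, we use the kernel
\[
 \Psi(w)=-\frac1w\int\psi'(u)e^{uw}\dd u,\qquad\text{for which}\qquad
 \psi(u)=\frac1{2\pi i}\int_{(1)}\Psi(w)e^{-uw}\dd w .
\]
Its only pole is at $0$, with residue $1$. Integrating by parts a small
multiple of $|w|^{1/2}$ times gives, for an absolute $c_0>0$,
\begin{equation}\label{eq:Psi}
 |\Psi(w)|\ll|w|^{-1}\max\bigl(e^{3\Re w/5},e^{7\Re w/10}\bigr)
 \exp(-c_0|w|^{1/2}).
\end{equation}

For a real function $b$ on the primes, let $d_b(n)$ be the coefficients of
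$\prod_p(1-p^{-s})^{-b(p)}$. For $0<\theta\le1$ put
\[
 D_{b,\theta}(z)=\sum_n\frac{d_b(n)\omega(n)}{n^{1/2+z/N}}\psi(u_n/\theta).
\]
This polynomial has length at most $T^{7\theta/10}$. We use three instances,
\[
 R=D_{\kappa,1/10}(0),\qquad Z(z)=D_{1,1}(z),\qquad
 M_\theta(z)=D_{-1,\theta}(z).
\]
In both families,
\begin{equation}\label{eq:mv}
 \E\Bigl|\sum_{n\le T^{9/10}}a_n\omega(n)\Bigr|^2
 =\bigl(1+O(T^{-1/10})\bigr)\sum_{n\le T^{9/10}}|a_n|^2 .
\end{equation}
In case (I) this is the Montgomery--Vaughan mean-value theorem \cite{MV}. In
case (II) it follows from orthogonality, with Cauchy--Schwarz for the missing
principal character. So in the mean square of such a polynomial we may replace
$\omega$ by a Steinhaus random completely multiplicative function
$\mathbf f$.

\begin{lemma}\label{lem:products}
For $1\le i\le m$ let $|b_i(p)|\le\kappa(p)$, $\Re z_i\ge0$ and
$0<\theta_i\le1$, where $\sum\theta_i\le5/4$. Then
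\[
 \E\Bigl|\prod_{i=1}^mD_{b_i,\theta_i}(z_i)\Bigr|^2
 \ll_{m,\theta_1,\dots,\theta_m}e^{S(\mathbf z)},\qquad\text{where}\quad
 S(\mathbf z)=\sum_p\frac1p\Bigl|\sum_{i=1}^mb_i(p)p^{-z_i/N}\Bigr|^2 .
\]
Moreover $\E|R|^2\asymp\cR$, where
$\cR=\exp(\sum_p\kappa(p)^2/p)\gg_{k,\rho}N^{k^2}$.
\end{lemma}

\begin{proof}
By \eqref{eq:mv} we may replace $\omega$ by $\mathbf f$. Put
$E_b(z)=\prod_p(1-\mathbf f(p)p^{-1/2-z/N})^{-b(p)}$, which is holomorphic
and bounded for $\Re z\ge-1$. Then
\begin{equation}\label{eq:mellin}
 D_{b,\theta}(z)=\frac1{2\pi i}\int_{(1)}E_b(z+w)\,\theta\Psi(\theta w)\dd w .
\end{equation}
We claim that whenever $\Re z_i\ge-1$ and $\Re(z_i+w_i)\ge-1$ for all $i$,
\begin{equation}\label{eq:euler}
 \E\Bigl|\prod_iE_{b_i}(z_i+w_i)\Bigr|^2
 \ll_me^{S(\mathbf z+\mathbf w)},\qquad
 |S(\mathbf z+\mathbf w)-S(\mathbf z)|\ll_m\sum_i|w_i|^{1/4}.
\end{equation}
The expectation is a product of local factors
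$\sum_{\nu\ge0}|e_\nu|^2p^{-\nu}$, where $e_0=1$,
$e_1=\sum_ib_i(p)p^{-(z_i+w_i)/N}$ and
\[
 |e_\nu|\le p^{\nu/N}\binom{m\kappa(p)+\nu-1}{\nu}\le(3m\kappa(p))^\nu .
\]
By \eqref{eq:kappa}, the terms with $\nu\ge2$ contribute $O_m(p^{-3/2})$.
Here we use the first bound for $p\ll_m1$ and the second for larger $p$. This
gives the first estimate in \eqref{eq:euler}. The shift $w_i$ changes
$p^{-z_i/N}$ by $O(\min(1,|w_i|u_p))$, so the second follows from
\eqref{eq:primesums}. The upper bound of the lemma now follows from
\eqref{eq:mellin}, \eqref{eq:euler}, \eqref{eq:Psi} and Minkowski's
inequality.

For the lower bound on $\E|R|^2$, let $u_*>0$ be a small absolute constant.
Form a random squarefree $n$ by including each prime $p\le T^{u_*}$
independently, with probability $\kappa(p)^2/(p+\kappa(p)^2)$. By
\eqref{eq:primesums}, the mean of $u_n$ is $O(u_*^{3/4})$. So $u_n\le3/50$,
and hence $\psi(10u_n)=1$, with probability at least $1/2$. It follows from
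\eqref{eq:mv} and \eqref{eq:kappa} that
\[
 \E|R|^2\gg\prod_{p\le T^{u_*}}\Bigl(1+\frac{\kappa(p)^2}{p}\Bigr)\gg\cR .
\]
Finally, the primes $k^8<p\le T^\rho$ give $\cR\gg_{k,\rho}N^{k^2}$.
\end{proof}

\subsubsection{Weighted second moments}

Let $\cS=\{z:0\le x\le\sqrt N,\ |y|\le T^{1/10}\}$. We compare $\cL$ with $Z$
by Ramachandra's reflection method \cite{Rama}.

\begin{lemma}\label{lem:reflect}
For $z\in\cS$,
\[
 |\cL(z)-Z(z)|\ll e^{-3x/5}\int_\R|Z(1+iy+iv)|\exp(-c_0|v|^{1/2})\dd v
 +T^{-1}.
\]
\end{lemma}

\begin{proof}
We have $Z(z)=\frac1{2\pi i}\int_{(N)}\cL(z+w)\Psi(w)\dd w$. Move the line to
$\Re(z+w)=-20N$. The pole at $0$ gives $\cL(z)$. In case (I) the pole of
$\zeta$ has $|w|\ge T$, and its residue is $O(T^{-1})$ by \eqref{eq:Psi}. On
the new line, \eqref{eq:fe} gives
\[
 \cL(z+w)=Y\Bigl(\frac12+\frac{z+w}N\Bigr)
 \sum_n\overline{\omega(n)}\,n^{-1/2+(z+w)/N}.
\]
Split the sum with the weights $\psi(u_n)$ and $1-\psi(u_n)$. By
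\eqref{eq:stirling} and \eqref{eq:Psi}, the second part contributes
\[
 \ll(T^{11/10})^{20}\,T^{-12}\sum_{n\ge T^{3/5}}n^{-41/2}\ll T^{-17/10}.
\]
The first part of the sum is the entire function
$\overline{Z(-\bar z-\bar w)}$ of $w$. For this part move the line back to
$w=-x-1+iv$. There $-\bar z-\bar w=1+iy+iv$, and the factor $Y$ is $O(|w|)$
by \eqref{eq:stirling}. Now apply \eqref{eq:Psi}.
\end{proof}

Let $\E_R$ denote expectation for the probability measure with density
$|R|^2/\E|R|^2$ on the family. Put
\[
 G(z)=\sum_p\frac{\kappa(p)(1-p^{-z/N})}{p}.
\]

\begin{lemma}\label{lem:weighted}
For $z,z'\in\cS$ and $0<\theta\le1/10$,
\begin{align}
 \E_R\bigl|\cL(z)M_\theta(z')e^{G(z)-G(z')}\bigr|^2
 &\ll_\theta(2+|z-z'|)^4,\label{eq:ratio}\\
 \E_R|\cL(z)M_\theta(z)-1|^2&\ll_\theta e^{-\theta x}.\label{eq:mollified}
\end{align}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:products} to $RZ(z)M_\theta(z')$. The exponent is
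\[
 S(0,z,z')=\log\cR-2\Re\bigl(G(z)-G(z')\bigr)
 +\sum_p\frac{|p^{-z/N}-p^{-z'/N}|^2}{p}.
\]
Since $|p^{-z/N}-p^{-z'/N}|\le\min(2,|z-z'|u_p)$, the last sum is at most
$4\log(2+|z-z'|)+O(1)$. This proves \eqref{eq:ratio} with $Z$ in place of
$\cL$. By \eqref{eq:euler}, replacing $Z(z)$ by $Z(1+iy+iv)$ changes the
exponent by $O((1+x+|v|)^{1/4})$. So Lemma~\ref{lem:reflect} and Minkowski's
inequality give
\begin{equation}\label{eq:difference}
 \E_R\bigl|(\cL(z)-Z(z))M_\theta(z')e^{G(z)-G(z')}\bigr|^2
 \ll_\theta e^{-x}(2+|z-z'|)^4 .
\end{equation}
The term $T^{-1}$ is harmless here, because $|M_\theta(z')|\ll T^{1/20}$,
$|e^{G(z)-G(z')}|\le N^{O_{k,\rho}(1)}$ and $x\le\sqrt N$. This proves
\eqref{eq:ratio}.

By \eqref{eq:difference} with $z'=z$, it is enough to prove
\eqref{eq:mollified} with $Z$ in place of $\cL$. The polynomial
$R\cdot(Z(z)M_\theta(z)-1)$ is short enough for \eqref{eq:mv}, so we pass to
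the Steinhaus model. Moving the line in \eqref{eq:mellin} to $\Re w=-x-1$
gives
\[
 Z(z)=E_1(z)+Z^\flat,\qquad M_\theta(z)=E_{-1}(z)+M^\flat,
\]
where $Z^\flat$ and $M^\flat$ are the integrals on the new line. Since
$E_1E_{-1}=1$,
\[
 Z(z)M_\theta(z)-1=E_1(z)M^\flat+Z^\flat E_{-1}(z)+Z^\flat M^\flat .
\]
Multiply by $R$, written in the form \eqref{eq:mellin}, and apply Minkowski's
inequality and \eqref{eq:euler} with $S(0,z,z)=\log\cR$. By \eqref{eq:Psi}
each of the three terms has $L^2$ norm
$O_\theta(\cR^{1/2}e^{-3\theta x/5})$. This proves \eqref{eq:mollified}.
\end{proof}

\subsubsection{The shape of a peak}

\begin{lemma}\label{lem:G}
We have $G'(z)\ll1$ for $x\ge-1$, and
\begin{align}
 G(z)&=az^{1/8}+O(1)&&(x\ge0,\ |z|\le\rho^{-1/2}),\label{eq:Glocal}\\
 |e^{-G(iy)}|&\ll(1+|y|)^{-6}(1+|y|/N)^{12}&&(y\in\R).\label{eq:Gglobal}
\end{align}
\end{lemma}

\begin{proof}
The bound for $G'$ follows from \eqref{eq:primesums}. By the same estimate,
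the primes $p\le T^\rho$ contribute $O(|z|\rho^{3/4})=O(1)$ in
\eqref{eq:Glocal}. By Mertens' theorem the contribution of the other primes
tends, uniformly as $T\to\infty$, to
\[
 6\int_\rho^1\frac{1-e^{-uz}}{u^{9/8}}\dd u
 =6\int_0^\infty\frac{1-e^{-uz}}{u^{9/8}}\dd u+O(1)=az^{1/8}+O(1).
\]
For \eqref{eq:Gglobal}, the inequality $\kappa(p)\ge6$ gives
\[
 \Re G(iy)\ge6\sum_p\frac{1-\cos(yu_p)}{p}
 =6\log\frac{N}{|\zeta(1+(1+iy)/N)|}+O(1).
\]
Now use $|\zeta(1+w)|\ll(1+|w|)^2/|w|$ for $\Re w>0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:peaks}]
Write $M=M_{1/10}$. We impose four conditions on $\omega$. By Markov's
inequality, each will fail with $\E_R$-probability at most $1/10$ if its
constants are chosen large enough.

The first condition, allowed by \eqref{eq:mollified}, is
\[
 \iint_\cS|\cL(z)M(z)-1|^2e^{x/10}(2+|z|)^{-3}\dd x\dd y\ll1 .
\]
The sub-mean-value inequality then gives
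$|\cL(z)M(z)-1|\ll e^{-x/20}(2+|z|)^{3/2}$ whenever the unit disc about $z$
lies in $\cS$. So there is an absolute $A_1\ge2$ such that
\begin{equation}\label{eq:zerofree}
 |\cL(z)M(z)|\ge\tfrac12
 \qquad\bigl(|z|\le\sqrt N-1,\ x\ge A_1\log(2+|z|)\bigr).
\end{equation}
Fix an absolute $x_0\ge1$ with $x_0\ge A_1\log(2+x_0)$. Then $\cL(x_0)\ne0$
and $|F_\omega(z)|\le2|\cL(z)M(x_0)|$. In the region \eqref{eq:zerofree} we
also have $|F_\omega(z)|^{-1}\le2|\cL(x_0)M(z)|$.

The second condition, allowed by \eqref{eq:ratio} and $G(x_0)\ll1$, is
\[
 \iint_\cS\Bigl(|\cL(z)M(x_0)e^{G(z)}|^2+|\cL(x_0)M(z)e^{-G(z)}|^2\Bigr)
 (2+|z|)^{-8}\dd x\dd y\ll1 .
\]
Again apply the sub-mean-value inequality on unit discs. For discs that cross
the imaginary axis use $G'\ll1$, together with the bound
$|\cL(-\bar z)|\ll|\cL(z)|$ for $z\in\cS$ and $x\le1$, which follows from
\eqref{eq:fe} and \eqref{eq:stirling}. We obtain
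\begin{align}
 |F_\omega(z)e^{G(z)}|&\ll(2+|z|)^4
 &&(0\le x\le\sqrt N-1,\ |y|\le T^{1/10}-1),\label{eq:upper}\\
 |F_\omega(z)e^{G(z)}|&\gg(2+|z|)^{-4}
 &&\text{in the region \eqref{eq:zerofree}}.\label{eq:lower}
\end{align}
For $|y|\le T^{1/10}-1$, the bound \eqref{eq:decay} follows from
\eqref{eq:upper} and Lemma~\ref{lem:G}. For larger $|y|$ it follows from
$|M(x_0)|\ll T^{1/20}$ and the convexity bound $|\cL(z)|\ll(T|y|)^{1/3}$,
which give $|F_\omega(z)|\ll|y|^5$. By \eqref{eq:Glocal}, \eqref{eq:upper}
and \eqref{eq:lower}, there is an absolute $A\ge A_1$ such that $F_\omega$
satisfies \eqref{eq:F2} and \eqref{eq:F3} for $|z|\le\rho^{-1/2}$. This is
our choice of $A$.

Next put $\theta=1/(10k)$. By \eqref{eq:mollified} we may choose a real
$x_1=x_1(k)\ge1$ and impose the third condition
$|\cL(x_1)M_\theta(x_1)|\ge1/2$. Lemma~\ref{lem:products} and
\eqref{eq:euler} give
\[
 \E_R|RM_\theta(x_1)^k|^2
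 \ll_k\exp\Bigl(\sum_p\frac{(2\kappa(p)-k)^2-\kappa(p)^2}{p}\Bigr)
 \ll_{k,\rho}1,
\]
since the summand vanishes for $k^8<p\le T^\rho$. The fourth condition is
$|RM_\theta(x_1)^k|\ll_{k,\rho}1$.

Let $\cG_0$ be the set on which all four conditions hold. There
\eqref{eq:upper} gives
$|R|\ll_{k,\rho}|\cL(x_1)|^k\ll_k|\cL(x_0)|^k$. Consequently
\begin{equation}\label{eq:mass0}
 \E\,\one_{\cG_0}|\cL(x_0)|^{2k}\gg_{k,\rho}\E\,\one_{\cG_0}|R|^2
 \ge\tfrac35\,\E|R|^2\gg_{k,\rho}N^{k^2}.
\end{equation}

Finally, consider any sequence of triples $(\rho,T,\omega)$ with $\rho\to0$,
$T\to\infty$, $T\ge T_0(k,\rho)$ and $\omega\in\cG_0$. By \eqref{eq:upper}
and \eqref{eq:fe}, the functions $F_\omega$ are eventually holomorphic and
uniformly bounded on each disc. Every locally uniform limit satisfies
\eqref{eq:F1}--\eqref{eq:F3}. So if $\rho$ is small and $T$ is large in terms
of $k$ and $\eta$, each $F_\omega$ with $\omega\in\cG_0$ is within $\eta/2$
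of a member of $\cF$ on $|z|\le1/\eta$. Fix such a $\rho$. The compact set
$\cF$ has a finite $\eta/2$-net for the supremum norm on this disc. Hence for
one member $F$ of the net, the set $\cG$ of $\omega\in\cG_0$ satisfying
\eqref{eq:close} carries a proportion $\gg_\eta1$ of the left side of
\eqref{eq:mass0}. This proves \eqref{eq:mass}.
\end{proof}

\section{Fourier transforms of large powers}\label{sec:fourier}

This section proves Proposition~\ref{prop:zeros}. We again write $z=x+iy$.
Let $F\in\cF$ and $x\ge4A\log(2+|z|)$. On the disc of radius $x/2$ about $z$,
the harmonic function $\log|F(w)\exp(aw^{1/8})|$ is $O(\log(2+|z|))$ by
\eqref{eq:F2} and \eqref{eq:F3}. The gradient estimate for harmonic functions
gives
\begin{equation}\label{eq:logder}
 \frac{F'}{F}(z)=-\frac a8z^{-7/8}+O\Bigl(\frac{\log(2+|z|)}{x}\Bigr).
\end{equation}

\subsection{The ends of the range}

\begin{proof}[Proof of Proposition~\ref{prop:zeros}(i)]
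By \eqref{eq:F1}, the meromorphic function $e^zF(z)/\overline{F(-\bar z)}$ is
a constant $\varpi$ of modulus $1$. Hence
$\Phi_F(k-c)=\varpi^k\overline{\Phi_F(c)}$, and it suffices to treat small
$\alpha=c/k>0$. All limits below are taken as $\alpha\to0$, uniformly in $F$
and $k\ge1$.

Define $\sigma>0$ and $\Lambda$ by $8\alpha\sigma=a\sigma^{1/8}=\Lambda$.
Then $\sigma\to\infty$ and $\log\sigma=o(\Lambda)$. Put
$g(w)=F(\sigma w)e^{\alpha\sigma w}$. By \eqref{eq:F2} and Cauchy's theorem,
for every $w_0$ with $\Re w_0>0$,
\begin{equation}\label{eq:laplace}
 \Phi_F(c)=\frac{\sigma}{2\pi}\int_\R g(w_0+iv)^k\dd v .
\end{equation}
On $|w-1|\le1/2$ the function $g$ has no zeros. There
$\phi=\Lambda^{-1}\log g$ satisfies $\phi'(w)=\frac18(1-w^{-7/8})+o(1)$, by
\eqref{eq:logder}. By Rouch\'e's theorem $\phi'$ has a zero $w_0=1+o(1)$.
Cauchy's estimates give $\phi''(w_0)=7/64+o(1)$ and
\[
 \phi(w_0+iv)-\phi(w_0)=-\bigl(\tfrac7{128}+o(1)\bigr)v^2+O(|v|^3)
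 \qquad(|v|\le1/4).
\]
Fix a small $v_0>0$ such that the real part of this is at most $-v^2/30$ for
$|v|\le v_0$.

The function $\Re(1+iv)^{1/8}$ is strictly increasing in $|v|$, and is
asymptotic to $\cos(\pi/16)|v|^{1/8}$. Hence
$\Re((w_0+iv)^{1/8}-w_0^{1/8})\ge2c_1|v|^{1/8}$ for $|v|\ge v_0$, with an
absolute $c_1>0$. In this range \eqref{eq:F2} and \eqref{eq:F3} give
\[
 \Bigl|\frac{g(w_0+iv)}{g(w_0)}\Bigr|
 \le\bigl(\sigma(2+|v|)\bigr)^{O(1)}e^{-2c_1\Lambda|v|^{1/8}}
 \le e^{-c_1\Lambda|v|^{1/8}} .
\]
After rescaling $v$ by $\sqrt{k\Lambda}$, dominated convergence gives
\[
 \sqrt{k\Lambda}\int_\R\Bigl(\frac{g(w_0+iv)}{g(w_0)}\Bigr)^k\dd v
 \longrightarrow\int_\R e^{-7v^2/128}\dd v>0 .
\]
So \eqref{eq:laplace} is non-zero for $0<\alpha\le\delta$, if $\delta$ is a
small absolute constant.
\end{proof}

\subsection{A minimax level}

In the middle of the range several saddle points may cancel, and we do not
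try to locate them. Fix $F\in\cF$ and $0<\alpha<1$, and put
$f(z)=F(z)e^{\alpha z}$. Call a piecewise smooth path from $-i\infty$ to
$i\infty$ \emph{admissible} if it follows the imaginary axis outside a
bounded set. Define
\[
 \lambda=\inf_{\gamma\ \mathrm{admissible}}\ \max_\gamma|f| .
\]

\begin{lemma}\label{lem:minimax}
We have $0<\lambda<\infty$, and there is $K\ge1$ with the following
properties.
\begin{enumerate}
\item[(i)] Every $F_1\in\cF$ satisfies $|F_1(iy)|\le\lambda K/(4|y|)$ for
$|y|\ge K$.
\item[(ii)] The points $\pm iK$ lie in different components of
$\{z:|f(z)|<\lambda\}$.
\item[(iii)] For each $\lambda_+\in(\lambda,2\lambda)$, the points $\pm iK$
are joined by a path in the square $Q=\{|x|,|y|\le K\}$ on which
$|f|<\lambda_+$.
\end{enumerate}
\end{lemma}

\begin{proof}
The imaginary axis shows that $\lambda<\infty$. For $x\ge0$, \eqref{eq:F1}
gives
\begin{equation}\label{eq:twosides}
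 |f(x+iy)|=|F(x+iy)|e^{\alpha x},\qquad
 |f(-x+iy)|=|F(x+iy)|e^{(1-\alpha)x}.
\end{equation}
By \eqref{eq:F3}, it follows that $|f(z)|\to\infty$ as $|z|\to\infty$ with
$|y|\le|x|$. Indent the real axis around the finitely many real zeros of $f$.
On the resulting curve $|f|$ is bounded away from $0$, and every admissible
path meets it. Thus $\lambda>0$.

Property (i) holds for large $K$ by \eqref{eq:F2}. It implies (ii), since
otherwise there would be an admissible path with $\max|f|<\lambda$.

For large $K$ we also have $|f|>2\lambda$ on
$\Sigma=\{|x|\ge K,\ |y|\le|x|\}$. By \eqref{eq:F2} and \eqref{eq:twosides},
$|f(x\pm iK)|\le\lambda/4$ for $|x|\le K^{1/16}$. For $K^{1/16}\le x\le K$,
\eqref{eq:logder} gives $(F'/F)(x\pm iK)=o(1)$ as $K\to\infty$. So by
\eqref{eq:twosides}, $|f(x\pm iK)|$ increases as $x$ moves away from $0$ in
the range $K^{1/16}\le|x|\le K$.

Now take an admissible path on which $|f|<\lambda_+$. It avoids $\Sigma$, and
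the complement of $Q\cup\Sigma$ has just an upper and a lower component. So
the path contains an arc in $Q$ from the bottom side to the top side. Join the
ends of this arc to $-iK$ and $iK$ along those sides. By the previous
paragraph, $|f|<\lambda_+$ on the added segments. This proves (iii).
\end{proof}

\subsection{The Cauchy transform}

Keep $f$, $\lambda$ and $K$ as above. Suppose that $F_n\to F$ in $\cF$, that
$\alpha_n\to\alpha$ through real values, and that $k=k_n\to\infty$. Put
$f_n(z)=F_n(z)e^{\alpha_nz}$. For $|z|>K$ define
\[
 \cC_n(z)=\int_{-iK}^{iK}\frac{f_n(w)^k}{z-w}\dd w
 =\sum_{j\ge0}\frac{\mu_{n,j}}{z^{j+1}},\qquad
 \mu_{n,j}=\int_{-iK}^{iK}w^jf_n(w)^k\dd w .
\]
Write $\|\cdot\|_r$ for the root mean square on the circle $|z|=r$, so that
\begin{equation}\label{eq:parseval}
 \|\cC_n\|_r^2=\sum_{j\ge0}|\mu_{n,j}|^2r^{-2j-2}.
\end{equation}
From now on implied constants may depend on everything except $n$.

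\begin{lemma}\label{lem:rate}
For each fixed $r\ge2K$ we have $\|\cC_n\|_r^{1/k}\to\lambda$.
\end{lemma}

\begin{proof}
For $|z|=r$, deform the integral to the path of
Lemma~\ref{lem:minimax}(iii). For large $n$ we have $|f_n|<\lambda_+$ there,
so $\|\cC_n\|_r\ll\lambda_+^k$. This gives the upper bound.

For the lower bound fix $\lambda_-\in(\lambda/2,\lambda)$. Let $U$ be the
component of $\{|f|<\lambda\}$ containing $iK$. Choose a smooth function
$\beta$ equal to $1$ near $[0,\lambda_-]$ and to $0$ near $[\lambda,\infty)$.
Put $\vartheta=\beta(|f|)$ on $U$ and $\vartheta=0$ elsewhere. Since
$|f|=\lambda$ on $\partial U$, the function $\vartheta$ is smooth on $\C$,
and $\mathrm d\vartheta$ is supported in $\{|f|>\lambda_-\}$. By
Lemma~\ref{lem:minimax}, $\vartheta(iK)=1$ and $\vartheta(-iK)=0$.

Let $\vartheta_1\in C_c^\infty(\C)$ equal $1$ on $|z|\le r+1$. For large $n$
we have $|f_n|>\lambda_-$ on the compact support of
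$\vartheta_1\,\mathrm d\vartheta$. Hence
$g_n=\vartheta_1f_n^{-k-1}\bar\partial\vartheta$, extended by zero, is
smooth. It has fixed compact support and $C^1$ norm $O(k\lambda_-^{-k})$. Its
convolution $v_n$ with $1/(\pi z)$ satisfies
\[
 \bar\partial v_n=g_n,\qquad |v_n|+|\partial v_n|\ll k\lambda_-^{-k}.
\]
Therefore $P_n=\vartheta-f_n^{k+1}v_n$ is holomorphic on $|z|<r+1$. There we
have $P_n'=f_n^kh_n$, where
\[
 h_n=f_n^{-k}\partial\vartheta-(k+1)f_n'v_n-f_n\partial v_n
 \ll k^2\lambda_-^{-k}.
\]
The function $h_n$ is continuous, and is holomorphic away from the zeros of
$f_n$. So it is holomorphic on $|z|<r+1$. Since
$|f_n(\pm iK)|\le\lambda/4<\lambda_-/2$, Cauchy's formula gives
\[
 \frac1{2\pi i}\oint_{|z|=r}h_n\cC_n\dd z=\int_{-iK}^{iK}f_n^kh_n\dd w
 =P_n(iK)-P_n(-iK)=1+O(k2^{-k}).
\]
Thus $\|\cC_n\|_r\gg k^{-2}\lambda_-^k$, and we let $\lambda_-\uparrow\lambda$.
\end{proof}

The next lemma compares two circles up to a constant factor.

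\begin{lemma}\label{lem:doubling}
There is $r\ge3K$ such that $\|\cC_n\|_{2r}\gg\|\cC_n\|_r$ for all large $n$.
\end{lemma}

\begin{proof}
Let $r\ge3K$ and $\eps>0$ be fixed. Split the Laurent series of $\cC_n'$ at
$j+1=\eps k$. By \eqref{eq:parseval},
\[
 \|\cC_n'\|_r\le\eps k\|\cC_n\|_r
 +\|\cC_n\|_{2K}\sup_{\ell>\eps k}\ell\,(2/3)^\ell .
\]
By Lemma~\ref{lem:rate} we have $\|\cC_n\|_{2K}=e^{o(k)}\|\cC_n\|_r$. As
$\eps$ is arbitrary,
\begin{equation}\label{eq:derivative}
 \|\cC_n'\|_r=o\bigl(k\|\cC_n\|_r\bigr).
\end{equation}

For $|z|>K$ define
\[
 \mathcal W_n(z)=f_n(z)\cC_n'(z)-kf_n'(z)\cC_n(z)
 +\left[\frac{f_n(w)^{k+1}}{z-w}\right]_{w=-iK}^{w=iK}.
\]
Writing the last term as the integral of its derivative in $w$, we find
\[
 \mathcal W_n(z)=\int_{-iK}^{iK}f_n(w)^k
 \left(\frac{f_n(w)+(z-w)f_n'(w)-f_n(z)}{(z-w)^2}
 +k\,\frac{f_n'(w)-f_n'(z)}{z-w}\right)\dd w .
\]
Both quotients are entire in $(z,w)$. So $\mathcal W_n$ extends to an entire
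function, and
\begin{equation}\label{eq:maxprinciple}
 \|\mathcal W_n\|_r\le\|\mathcal W_n\|_{2r}.
\end{equation}

On $|z|=r$ the endpoint term is $O((\lambda/4)^k)$, which is
$o(\|\cC_n\|_r)$ by Lemma~\ref{lem:rate}. Together with
\eqref{eq:derivative} and $f_n'\to f'$, this shows that for every fixed
$r\ge3K$,
\[
 \|\mathcal W_n+kf'\cC_n\|_r=o\bigl(k\|\cC_n\|_r\bigr).
\]
Since $f$ is not constant, we can choose $r\ge3K$ so that $f'$ has no zero on
$|z|=r$. Use the last estimate at $r$ and at $2r$ in \eqref{eq:maxprinciple}.
This gives
\[
 \Bigl(\min_{|z|=r}|f'|-o(1)\Bigr)\|\cC_n\|_r
 \le\Bigl(\max_{|z|=2r}|f'|+o(1)\Bigr)\|\cC_n\|_{2r},
\]
as required.
\end{proof}

\subsection{The middle of the range}

\begin{proof}[Proof of Proposition~\ref{prop:zeros}(ii)]
Suppose that no pair $k_0,J$ works. Then for each $n$ there are $k=k_n\ge n$,
$F_n\in\cF$ and $\alpha_n\in[\delta,1-\delta]$ such that
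$\Phi_{F_n}^{(j)}(k\alpha_n)=0$ for $0\le j\le n$. After passing to a
subsequence, we may assume that $F_n\to F\in\cF$ and
$\alpha_n\to\alpha\in(0,1)$. In the notation above, the vanishing says that
\[
 \int_{-i\infty}^{i\infty}w^jf_n(w)^k\dd w=0\qquad(0\le j\le n).
\]
Fix a positive integer $\ell$. For $j<\ell$ and large $n$,
Lemma~\ref{lem:minimax}(i) then gives
\[
 |\mu_{n,j}|\le2\int_K^\infty y^j\Bigl(\frac{\lambda K}{4y}\Bigr)^k\dd y
 \ll_\ell(\lambda/4)^k .
\]
Take $r$ from Lemma~\ref{lem:doubling}. By \eqref{eq:parseval} and
Lemma~\ref{lem:rate},
\[
 \|\cC_n\|_{2r}\le2^{-\ell}\|\cC_n\|_r+O_\ell\bigl((\lambda/4)^k\bigr)
 =\bigl(2^{-\ell}+o(1)\bigr)\|\cC_n\|_r .
\]
Since $\ell$ is arbitrary, $\|\cC_n\|_{2r}/\|\cC_n\|_r\to0$. This contradicts
Lemma~\ref{lem:doubling}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BaCa}
S. Baluyot and C. Castillo,
\emph{Sign changes of the error term in the Piltz divisor problem},
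arXiv:2302.08003.

\bibitem{BC}
S. Bettin and J. B. Conrey,
\emph{Averages of long Dirichlet polynomials},
Riv. Mat. Univ. Parma \textbf{12} (2021), 1--27.

\bibitem{BF}
R. de la Bret\`eche and D. Fiorilli,
\emph{Major arcs and moments of arithmetical sequences},
Amer. J. Math. \textbf{142} (2020), 45--77.

\bibitem{CNN}
R. Chhaibi, J. Najnudel and A. Nikeghbali,
\emph{The circular unitary ensemble and the Riemann zeta function: the
microscopic landscape and a new approach to ratios},
Invent. Math. \textbf{207} (2017), 23--113.

\bibitem{DWZ}
Z. Dong, W. Wang and H. Zhang,
\emph{High moments of zeta sums} (also circulated as \emph{Lower bounds for
high moments of zeta sums}), arXiv:2506.09334.

\bibitem{DvdK}
J. J. Duistermaat and W. van der Kallen,
\emph{Constant terms in powers of a Laurent polynomial},
Indag. Math. (N.S.) \textbf{9} (1998), 221--231.

\bibitem{Harper}
A. J. Harper,
\emph{Moments of random multiplicative functions, II: High moments},
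Algebra Number Theory \textbf{13} (2019), 2277--2321.

\bibitem{HS}
A. J. Harper and K. Soundararajan,
\emph{Lower bounds for the variance of sequences in arithmetic progressions:
primes and divisor functions},
Q. J. Math. \textbf{68} (2017), 97--123.

\bibitem{Ivic}
A. Ivi\'c,
\emph{On the divisor function and the Riemann zeta-function in short
intervals}, Ramanujan J. \textbf{19} (2009), 207--224.

\bibitem{Jutila}
M. Jutila,
\emph{On the divisor problem for short intervals},
Ann. Univ. Turku. Ser. A I \textbf{186} (1984), 23--30.

\bibitem{KRRR}
J. P. Keating, B. Rodgers, E. Roditty-Gershon and Z. Rudnick,
\emph{Sums of divisor functions in $\mathbb F_q[t]$ and matrix integrals},
Math. Z. \textbf{288} (2018), 167--198.

\bibitem{KR}
E. Kowalski and G. Ricotta,
\emph{Fourier coefficients of $GL(N)$ automorphic forms in arithmetic
progressions}, Geom. Funct. Anal. \textbf{24} (2014), 1229--1297.

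\bibitem{Lester}
S. Lester,
\emph{On the variance of sums of divisor functions in short intervals},
Proc. Amer. Math. Soc. \textbf{144} (2016), 5015--5027.

\bibitem{Mastro}
D. Mastrostefano,
\emph{A lower bound for the variance of generalized divisor functions in
arithmetic progressions}, arXiv:2004.05602.

\bibitem{MTB}
M. B. Milinovich and C. L. Turnage-Butterbaugh,
\emph{Moments of products of automorphic $L$-functions},
J. Number Theory \textbf{139} (2014), 175--204.

\bibitem{MV}
H. L. Montgomery and R. C. Vaughan,
\emph{Hilbert's inequality},
J. London Math. Soc. (2) \textbf{8} (1974), 73--82.

\bibitem{Nguyen}
D. T. Nguyen,
\emph{Variance of the $k$-fold divisor function in arithmetic progressions
for individual modulus}, arXiv:2205.02354.

\bibitem{Rama}
K. Ramachandra,
\emph{A simple proof of the mean fourth power estimate for $\zeta(1/2+it)$
and $L(1/2+it,\chi)$},
Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{1} (1974), 81--97.

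\bibitem{RS}
B. Rodgers and K. Soundararajan,
\emph{The variance of divisor sums in arithmetic progressions},
Forum Math. \textbf{30} (2018), 269--293.

\bibitem{Selberg}
A. Selberg,
\emph{Contributions to the theory of the Riemann zeta-function},
Arch. Math. Naturvid. \textbf{48} (1946), 89--155.

\bibitem{Sound}
K. Soundararajan,
\emph{Extreme values of zeta and $L$-functions},
Math. Ann. \textbf{342} (2008), 467--486.

\bibitem{Stothers}
W. W. Stothers,
\emph{Polynomial identities and Hauptmoduln},
Quart. J. Math. Oxford (2) \textbf{32} (1981), 349--370.

\bibitem{Szabo}
B. Szab\'o,
\emph{A lower bound on high moments of character sums}, arXiv:2409.13436.

\end{thebibliography}

\end{document}
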